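\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\pf}[1]{\noindent{\sc #1.}\ }
\newcommand{\step}[2]{\par\medskip\noindent{\bf STEP #1.} {\sl #2}\par\smallskip\noindent}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Exotic singularities of minimizers of the Mumford-Shah functional in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent By a parity argument, we prove that minimizers of the Mumford-Shah functional in $\R^3$ can have points at which no blow-up is a plane, a cone of type $\mathbb Y$ or $\mathbb T$, or a crack-front. Such points occur in every minimizer for a nonempty open set of data, which contains smooth functions. In particular, the list of known global minimizers in $\R^3$ is incomplete, as predicted by David and in contrast with the planar case. We show also that the new minimizers do not have the shape proposed for them: a global minimizer whose discontinuity set is a polyhedral cone is one of the known ones.
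\end{abstract}

\section{Introduction}

We study the singularities of minimizers of the Mumford-Shah functional (see \cite{MS})
\begin{equation}\label{F}
F(u)=\int_\Omega|\nabla u|^2\,dx+\HH^{n-1}(S_u)+\beta\int_\Omega(u-g)^2\,dx ,
\end{equation}
where $\Omega\subset\R^n$ is bounded and open, $\beta>0$, $g\in L^\infty(\Omega)$, and $S_u$ is the discontinuity set of the unknown $u\in SBV(\Omega)$. The local structure of a minimizer is described by its blow-ups, which are global minimizers in the sense of Bonnet \cite{Bon} (see Section 2).

In the plane, the global minimizers with a nonempty discontinuity set include the locally constant functions which jump on a line or on a propeller (three half-lines meeting at $120^\circ$), and the cracktip
\begin{equation}\label{U}
U(\rho,\theta)=\sqrt{2\rho/\pi}\,\sin(\theta/2),\qquad -\pi<\theta<\pi .
\end{equation}
Calibrations give the local minimality of the first two models \cite{ABD}, and more generally of solutions of the Euler conditions near an analytic curve \cite{MM} or a rectilinear triple junction \cite{Mor}. The minimality of (\ref{U}) is due to Bonnet and David \cite{BD}. The Mumford-Shah conjecture amounts to the absence of any further, or \emph{exotic}, planar global minimizer, and proofs of it have recently been given in \cite{Dea} and \cite{OAI}.

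In $\R^3$ the known examples are the following. We call \emph{minimal cones} the planes, the cones of type $\mathbb Y$ (a propeller times a line), and the cones of type $\mathbb T$ (the cone over the edges of a regular tetrahedron). The \emph{spine} of a minimal cone is the union of the half-lines along which three faces meet. A \emph{crack-front} is obtained by a rigid motion and the addition of a constant from (\ref{U}), regarded as a function of the cylindrical coordinates $(\rho,\theta,z)$. Its discontinuity set is a half-plane.

\begin{definition}
A global minimizer in $\R^3$ is standard if it is a crack-front, or if it is locally constant and its discontinuity set is empty or a minimal cone. If $u$ minimizes (\ref{F}), a point of $\overline{S_u}\cap\Omega$ is exotic if no blow-up of $u$ at that point is standard.
\end{definition}

David \cite[Sections 76 and 80]{Dav} argued heuristically that some other global minimizer should exist, in order to describe the end of a curve of triple junctions. He proposed to complete the list by a cone made of three plane sectors with a common edge. The numerical study of Merlet \cite{Mer} rejected this candidate, and the rigorous results obtained later by Lemenant \cite{L1,L3} all exclude new minimizers in particular classes. To our knowledge the existence question has remained open. We answer it in the following strong form.

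\begin{theorem}\label{main}
Let $\Omega$ be a nonempty bounded open subset of $\R^3$. For every sufficiently large $\beta$ there exist $g_*\in C_c^\infty(\Omega)$ and $\varepsilon>0$ such that, if $\|g-g_*\|_\infty<\varepsilon$, then every minimizer of (\ref{F}) has an exotic point in $\Omega$.
\end{theorem}

Thus exotic points cannot be avoided by taking smooth or generic data. The point we find is a limit of triple junction points, and its blow-ups give the following result.

\begin{cor}\label{cor}
There exists a global minimizer $(u,K)$ in $\R^3$ which is not standard. It satisfies $\int_{B_r}|\nabla u|^2dx\ge cr^2$ for some $c>0$ and every $r>0$, and it is not invariant under the translations along any line.
\end{cor}

The last assertion is the only place where we use the planar classification of \cite{Dea}.

Since we have no candidate to calibrate, the proof of Theorem \ref{main} is indirect. We glue one propeller and three cracktips into a compactly supported planar function, and show that it is the unique minimizer of (\ref{F}) for a suitable datum. The use of a large $\beta$ to force minimality goes back to \cite{ABD} and \cite{Mrn}. We then extend the datum to a long finite cylinder. For every minimizer there is a cube whose boundary is crossed by an odd number of triple curves. As these curves meet four at a time at points of type $\mathbb T$, they must end at some other point. The main difficulty is to show that they can neither end on a crack-front nor run along it at a very small scale. For this we prove a Liouville theorem, which uses the planar linearization studied in \cite{AM} and \cite{DFG}. The idea of following a triple curve to its end is David's; in a similar spirit, a graph argument is used in \cite{DDF} to produce a planar cracktip.

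It is natural to ask what the new minimizers look like. In all the known examples, and in David's proposal, the discontinuity set has flat faces. Our second theorem shows that this cannot happen at an exotic point.

\begin{theorem}\label{poly}
Let $(u,K)$ be a global minimizer in $\R^3$ such that $K$ is the cone over a finite union of arcs of great circles. Then $(u,K)$ is standard.
\end{theorem}

This proves the numerical conclusion of \cite{Mer} and extends the results of \cite{L1} on sectors and wings. Together, the two theorems show that there is a global minimizer whose discontinuity set is not a polyhedral cone. We do not identify it, and we do not know whether it is a cone at all.

The paper is organized as follows. Section 2 collects the known results we use. In Section 3 we prove the rigidity of the crack-front. Section 4 contains the proof of Theorem \ref{main} and Corollary \ref{cor}, and Section 5 that of Theorem \ref{poly}.

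\section{Preliminary results}

We consider pairs $(u,K)$ with $K$ closed and $u\in W^{1,2}_{\rm loc}$ outside $K$, and we set
$$E(u,K;A):=\int_{A\setminus K}|\nabla u|^2dx+\HH^{n-1}(K\cap A).$$
For $u\in SBV$ we write $E(u;A)$ for the same quantity with $S_u$ in place of $K$. A pair is a \emph{global minimizer} in $\R^n$ if, for every ball $B$, it has least energy in $B$ among the pairs $(v,K')$ which agree with it outside a compact subset of $B$ and for which $K'$ separates any two points outside $B$ that are separated by $K$. We always assume that $K$ is the support of $\HH^{n-1}|_K$; the set $K$ is rectifiable. Adding a locally constant function preserves global minimality.

Minimizers of (\ref{F}) exist, satisfy $|u|\le\|g\|_\infty$, and are identified with the pairs $(u,\overline{S_u}\cap\Omega)$ (see \cite{DCL,AFP}). We put $\kappa:=\beta\|g\|_\infty^2$ for such a minimizer, and $\kappa:=0$ for a global minimizer. The rescaling
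$$u_{p,r}(x):=r^{-1/2}u(p+rx),\qquad K_{p,r}:=(K-p)/r$$
changes $\beta$ into $r^2\beta$ and $\kappa$ into $r\kappa$. A sequence of minimizers of either kind is \emph{admissible} if the domains exhaust $\R^3$ and $\kappa_k\to0$. It \emph{converges} to $(u,K)$ if $K_k\to K$ locally in the Hausdorff sense and $\nabla u_k\to\nabla u$ in $L^2_{\rm loc}$. A \emph{blow-up} at $p$ is a limit of $(u_{p,r_k},K_{p,r_k})$ with $r_k\to0$.

A point of $K$ is \emph{regular} if $K$ is a $C^1$ surface near it, and \emph{singular} otherwise. We denote by $Z$ the set of singular points near which $K$ is the image of a minimal cone under a $C^1$ diffeomorphism. Near each of its points, $Z$ is an arc or the union of four arcs with a common endpoint.

We shall use the following results. In (A)--(C) we take $n=3$, and the constants are absolute.
\begin{description}
\item[(A)] If $B_r(p)$ lies in the domain and $r\kappa\le c$, then $E(u,K;B_r(p))\le Cr^2$. If also $p\in K$, then $\HH^2(K\cap B_r(p))\ge cr^2$ (see \cite{DCL,Dav}).

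\item[(B)] Every admissible sequence has a subsequence converging to a global minimizer \cite[Sections 37, 38, 40]{Dav}. A global minimizer with $\nabla u=0$ is standard \cite{Dav2}.

\item[(C)] Let $p\in K$, let $B_r(p)$ lie in the domain, and let $r\kappa\le\varepsilon_0$. Assume either that $K$ is within Hausdorff distance $\varepsilon_0r$, in $B_r(p)$, of a minimal cone centred at $p$, or that $\int_{B_r(p)}|\nabla u|^2\le\varepsilon_0r^2$. Then $K$ coincides in $B_{cr}(p)$ with the image of a minimal cone (the given one, in the first case) under a $C^{1,\alpha}$ diffeomorphism \cite{L2}. In the flat case with small Dirichlet energy, $K$ is a graph with uniform $C^{1,\alpha}$ bounds \cite[Chapter 8]{AFP}.

\item[(D)] A planar global minimizer with $K$ nonempty and connected is a line, a propeller, or a cracktip \cite{Bon}. The cracktip minimizes $E$ under all compactly supported perturbations, and a planar global minimizer whose rescalings converge to a cracktip as $r\to\infty$ is a cracktip \cite{BD}. A function with three distinct constant values on the sectors of a propeller minimizes $E$, for its own boundary values, in small discs around the centre \cite{ABD}.
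\end{description}

By (C), near a regular point of the limit, the sets $K_k$ of a convergent sequence are graphs converging in $C^1$. For global minimizers, Schauder estimates give smooth convergence of these graphs and of $\nabla u_k$ on each side. In particular, limits of singular points are singular.

The cross-section of a global minimizer in $\R^3$ which is invariant in one direction is a planar global minimizer. Indeed, a better planar competitor could be used along a long cylinder, at the fixed cost of adding the two bases to $K$.

Finally, inner and outer variations of a global minimizer give
\begin{equation}\label{euler}
\dive S=0,\qquad S:=(|\nabla u|^2I-2\nabla u\otimes\nabla u)\,dx+(I-\nu\otimes\nu)\,\HH^{n-1}|_K,\qquad \int\nabla u\cdot\nabla\phi\,dx=0,
\end{equation}
where $\nu$ is the normal to $K$ and $\phi\in W^{1,2}(\R^n\setminus K)$ has bounded support. Thus $u$ is harmonic, and at regular points $\partial_\nu u^\pm=0$ and the mean curvature of $K$ equals the jump of $|\nabla u|^2$.

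\section{Rigidity of the crack-front}

This section is devoted to the following result.

\begin{prop}\label{front}
If an admissible sequence $(u_k,K_k)$ converges to a crack-front, then every bounded set is disjoint from the corresponding sets $Z_k$ for $k$ large.
\end{prop}

Given a crack-front, we choose coordinates $(x,y,z)$ and subtract a constant so that it takes the form (\ref{U}). We say that a pair has \emph{deviation} $W=(f,a)$ from it, over a region of the half-plane $\{(\rho,z):\rho>0\}$, if there
\begin{equation}\label{dev}
K=\{\theta=\pi+f(\rho,z)\},\qquad u(\rho,\theta+f,z)=U(\rho,\theta)+\rho^{1/2}a(\rho,\theta,z),
\end{equation}
with $f$ and $a$ smooth for $\theta\in[-\pi,\pi]$. We denote by $|W|(\rho,z)$ the maximum over $\theta$ of the absolute values of $f$, $a$, and their derivatives of order at most two with respect to $\rho\partial_\rho$, $\rho\partial_z$, $\partial_\theta$. This quantity is scale invariant.

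Suppose that a global minimizer has $|W|\le\delta$, with $\delta$ small, on a disc centred at $(\rho,z)$ of radius $\rho/2$. Then the scaled derivatives of $W$ of order $j$ are bounded by $C_j\delta$ on the disc of half the radius. This follows by applying Schauder estimates alternately to the curvature equation and to the Neumann problem, since $W=0$ is a solution.

\subsection{The linearized problem}

Suppose that $W_k/\delta_k\to(f,a)$ for a sequence of global minimizers, with $\delta_k\to0$. Set $v:=\rho^{1/2}a-fU_\theta$ and $\varphi:=-\rho f$. These are the variation of $u$ and the displacement of $K$ in the direction $y$. Let $v^\pm$ be the values at $\theta=\pm\pi$, and let $m:=(2\pi\rho)^{-1/2}$, so that $U_\rho^\pm=\pm m$. Linearizing the Euler conditions, we find that $V=(v,\varphi)$ satisfies
\begin{gather}
v_\theta^\pm=\mp\rho\,(m\varphi)_\rho,\label{bc}\\
LV+V_{zz}=0,\qquad LV:=\big(v_{xx}+v_{yy},\ \varphi_{\rho\rho}+2m(v^++v^-)_\rho\big).\label{jac}
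\end{gather}
For planar fields we put
$$\langle V,\tilde V\rangle:=2\int_{\R^2}v\tilde v\,dx\,dy+\int_0^\infty\varphi\tilde\varphi\,d\rho .$$
We write $V=O(\rho^\alpha)$ if $\rho^{-\alpha}v$ and $\rho^{-\alpha-1/2}\varphi$ are bounded, together with each of their derivatives with respect to $\rho\partial_\rho$ and $\partial_\theta$.

Let $\G$ be the four-dimensional space spanned by $(1,0)$ and by the fields $(-X\cdot\nabla U,X\cdot e_y)$, where $X$ is an infinitesimal rigid motion of the plane. We call $G\in\G$ a \emph{translation} if it comes from a constant $X$. With these generators we associate the currents $J_G=2\nabla u\,dx$ and $J_G=SX$, respectively, which are divergence free by (\ref{euler}). For any cracktip their fluxes through circles vanish.

Let $N_G(V,\rho)$ be the derivative at (\ref{U}), in the direction $V$, of the flux of $J_G$ through the circle of radius $\rho$. For a smooth planar pair satisfying the Neumann condition, $\dive(SX)$ consists of $-2\Delta u\,X\cdot\nabla u$ and, on $K$, of $X\cdot\nu$ times the defect in the curvature equation. Hence every planar $V$ satisfying (\ref{bc}) obeys
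\begin{equation}\label{green}
N_G(V,\rho_2)-N_G(V,\rho_1)=\langle 1_{\{\rho_1<\rho<\rho_2\}}LV,G\rangle .
\end{equation}
We call $V$ \emph{balanced} if $\liminf_{\rho\to0}|N_G(V,\rho)|=0$ for every $G\in\G$.

\begin{lemma}\label{planar}
Let $V$ be a smooth planar field satisfying (\ref{bc}).
\begin{description}
\item[i)] If $LV=0$ and $V=O(\rho^\alpha)$ on $(0,\infty)$, with $\alpha=3/4$ or $\alpha=-3/4$, then $V=0$.
\item[ii)] If $V$ is balanced and $V,LV=O(\rho^{-3/4})$ near $0$, then $V=G+O(\rho^{3/4})$ near $0$ for some $G\in\G$.
\item[iii)] If $V$ is as in ii) and $V=O(\rho^{-2})$ at infinity, then $\langle LV,V\rangle\le0$.
\end{description}
\end{lemma}

\pf{Proof} In terms of $t=\log\rho$ and $\psi=m\varphi$, the homogeneous problem has constant coefficients:
$$v_{tt}+v_{\theta\theta}=0,\qquad v^\pm_\theta=\mp\psi_t,\qquad \psi_{tt}-\tfrac14\psi+\tfrac1\pi(v^++v^-)_t=0 .$$
The Laplace transform replaces $\partial_t$ by $\alpha$ and gives a boundary value problem in $\theta$. Its determinant is $\cos\pi\alpha$ for the odd part of $v$. For the even part, coupled with $\psi$, it is $\alpha\,d(\alpha)$, where
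$$d(\alpha):=(\alpha^2-\tfrac14)\sin\pi\alpha+\frac2\pi\alpha\cos\pi\alpha
=\frac2\pi\,\alpha(\alpha^2-\tfrac14)\cos\pi\alpha\sum_{j\ge1}\frac1{(j+\frac12)^2-\alpha^2}.$$
Here we used the partial fraction expansion of the tangent. For $|{\rm Re}\,\alpha|\le1$ each term of the sum has positive real part. So the only zeros of $d$ in this strip are $0$, which is simple, and $\pm1/2$, which are double. The inverse of the transformed problem is meromorphic, and polynomially bounded in the strip for large $|{\rm Im}\,\alpha|$. It has no poles on the lines ${\rm Re}\,\alpha=\pm3/4$, and this gives i).

To prove ii), we cut $V$ off away from $0$ and shift the contour in the inversion formula. The right-hand side of the equations is $O(e^{5t/4})$ as $t\to-\infty$. Therefore $V$ equals, up to $O(\rho^{3/4})$, a combination of the eight solutions associated with the exponents $0,\pm1/2$. Four of them span $\G$. To describe the others, note that
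$$V_\alpha:=\big(\rho^\alpha\cos\alpha\theta,\ \sqrt{2\pi}\sin(\pi\alpha)\rho^{\alpha+1/2}\big)$$
satisfies (\ref{bc}) and $LV_\alpha=(0,\sqrt{2\pi}\,d(\alpha)\rho^{\alpha-3/2})$. The remaining solutions are
$$(U,0),\qquad(\log\rho,\,16\rho m),\qquad\partial_\alpha V_\alpha|_{\alpha=1/2},\qquad\partial_\alpha V_\alpha|_{\alpha=-1/2}.$$
We pair them, in this order, with the elements of $\G$ given by $e_x$, the constant, $e_y$, and the rotation.

The flux of $Se_x$ for $(1+s)U$ is $(1+s)^2-1$, so the first value of $N_G$ is $2$. The second is
$$2\rho\int_{-\pi}^\pi v_\rho\,d\theta-4m\varphi=4\pi-32/\pi\ne0.$$
For $e_y$ and the rotation, (\ref{green}) and homogeneity give
$$N_G(V_\alpha,\rho)=\pm\sqrt{2\pi}\,\frac{d(\alpha)}{\alpha\mp1/2}\,\rho^{\alpha\mp1/2},$$
whose derivative at $\alpha=\pm1/2$ is not zero, because the zeros of $d$ are exactly double. The other pairings vanish. Indeed, they are constant in $\rho$, so they can be nonzero only for opposite exponents, and the two fields must have the same parity under $(x,y,u)\mapsto(x,-y,-u)$. Moreover $N_G=0$ on $\G$, since all cracktips have zero flux, and $N_G\to0$ on the remainder. As $V$ is balanced, the four additional solutions do not occur. This proves ii).

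For iii), write $V=G_0+V_1$, where $G_0$ is a translation plus a constant and $V_1=O(\rho^{1/2})$ near $0$. By (\ref{green}), $\langle LV,G_0\rangle=0$, so $\langle LV,V\rangle=\langle LV_1,V_1\rangle$. At infinity $V_1$ is a constant plus $O(\rho^{-1/2})$. If now $v,\psi$ refer to $V_1$, an integration by parts gives
$$-\langle LV_1,V_1\rangle=2\iint(v_t^2+v_\theta^2)\,d\theta\,dt+2\pi\int(\psi_t^2+\tfrac14\psi^2)\,dt-4\int\psi\,(v^++v^-)_t\,dt .$$
This is nonnegative, because $8<\pi^2$ and
$$4\int\psi\,(v^++v^-)_t=\frac4\pi\iint(\psi v_t-\theta\psi_tv_\theta)\le2\iint(v_t^2+v_\theta^2)+\int\Big(\frac4\pi\psi^2+\frac{4\pi}3\psi_t^2\Big).$$
\qed

Let $\mathcal T$ be the space of fields $G+zG'$, where $G\in\G$ and $G'$ is a translation. It is the tangent space at (\ref{U}) to the six-dimensional family of crack-fronts.

\begin{lemma}\label{linear}
Let $V$ solve (\ref{bc}) and (\ref{jac}). Assume that, for every $R\ge2$, each scaled derivative of order $j\ge0$ of the corresponding $W$ is bounded by $C_j\log R\,(R/\rho)^{5/4}$ for $\rho,|z|\le R$. Assume also that $\int\chi V\,dz$ is balanced for every $\chi\in C_c^\infty(\R)$. Then $V\in\mathcal T$.
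\end{lemma}

\pf{Proof} Since $\mathcal T$ is finite dimensional, we may mollify $V$ in $z$. Then every $\partial_z^jV(\cdot,z)$ is balanced. It is $O(\rho^{-3/4})$ near $0$ and $O(\rho^{1/2-j}\log\rho)$ at infinity, with constants growing polynomially in $z$. By (\ref{jac}) and Lemma \ref{planar} iii), for $j\ge3$ the field $Y=\partial_z^jV$ satisfies
$$\frac12\frac{d^2}{dz^2}\langle Y,Y\rangle=\langle Y_z,Y_z\rangle-\langle LY,Y\rangle\ge\langle Y_z,Y_z\rangle .$$
Hence $\int_{-R}^R\langle Y_z,Y_z\rangle\,dz\le CR^{-2}\int_{-2R}^{2R}\langle Y,Y\rangle\,dz$. Iterating and letting $R\to\infty$, we see that $V$ is a polynomial $\sum_{j=0}^Nz^jV_j$.

Each $V_j$ is balanced, is $O(\rho^{-3/4})$ near $0$, and is $O(\rho^{1/2-j}\log\rho)$ at infinity. Since $LV_N=0$, parts ii) and i) of Lemma \ref{planar} give $V_N\in\G$. By the decay at infinity, we can take $N\le1$, and $V_1$ is a translation. Then $LV_0=0$, and in the same way $V_0\in\G$. \qed

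\subsection{A Liouville theorem}

Let $p$ be a singular point of a global minimizer. We define $h(p,R)$ as the infimum of the numbers $h\in(0,1/100)$ for which there is a crack-front, with coordinates such that $z(p)=0$ and $\rho(p)<R/2$, from which the pair has a deviation satisfying
$$|W|\le(hR/\rho)^{5/4}\qquad\text{for }hR\le\rho\le R,\ |z|\le R .$$
Since $p$ is singular, this forces $\rho(p)\le hR$. What matters about the exponent $5/4$ is that it lies between $1$ and $3/2$.

\begin{lemma}\label{liouville}
There is $h_0>0$ such that a global minimizer with $h(p,R)\le h_0$ for every $R\ge1$ is a crack-front.
\end{lemma}

\pf{Proof} If $h(p,R)=0$ for every $R\ge1$, the pair is clearly a crack-front. So, if the lemma is false, after rescaling we find global minimizers $(u_k,K_k)$, singular points $p_k$, and $h_k\to0$ such that
\begin{equation}\label{contra}
h(p_k,R)<h_k\quad\text{for every }R\ge1,\qquad h(p_k,1)>h_k/2 .
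\end{equation}
Put $M_k:=h_k^{5/4}$, and let $W_k$ be the deviation from the crack-front given by (\ref{contra}) for $R=1$.

\step{1}{For every $R\ge2$ and for $k$ large, $W_k$ is defined and satisfies
\begin{equation}\label{bound}
|W_k|\le CM_k\log R\,(R/\rho)^{5/4}\qquad\text{for }C_Rh_k\le\rho\le R,\ |z|\le R .
\end{equation}}
Choose a crack-front at each scale $2^j$ by (\ref{contra}). Two consecutive ones are both $CM_k$-close to the pair on a region of size $2^j$. Hence they differ by a rotation about $p_k$ of angle $O(M_k)$, a translation of length $O(2^jM_k)$, and a constant $O(2^{j/2}M_k)$. (To compare the edges, note that $|\nabla U|^{-4}=4\pi^2\rho^2$ is a quadratic polynomial; then compare the half-planes and the values.) We sum up to the first $2^j\ge8R$. Passing from that crack-front to the first one adds at most $CM_kR\log R/\rho$ to the deviation, and (\ref{bound}) follows.

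\step{2}{The measures $\mu_k:=(\partial_zu_k)^2dx+\nu_z^2\,\HH^2|_{K_k}$ satisfy $\mu_k(\{\rho,|z|\le R\})\le C_RM_k^2$.}
We drop the index $k$, use (\ref{bound}) with $4R$, and let the constants depend on $R$. We call \emph{core} the tube $\{\rho<Ch\}$ left out in (\ref{bound}). Near its lateral boundary $|u|\le Ch^{1/2}$. Let $\tilde u$ equal $u$ outside the core, and let it be the truncation of $u$ at the levels $\pm Ch^{1/2}$ inside.

Let $\chi(z)$ and $\eta(\rho)$ be cut-off functions, equal to $1$ for $|z|,\rho\le R$ and to $0$ for $|z|,\rho\ge2R$, with $\eta'\le0$. Put $x':=(x,y,0)$ and $J:=Sx'+\tilde u\nabla u\,dx$. Testing (\ref{euler}) with $\chi^2\eta x'$ and $\chi^2\eta\tilde u$, and adding, we obtain
\begin{equation}\label{poho}
\int\chi^2\eta\,(|\nabla\tilde u|^2+2u_z^2)\,dx+\int_K\chi^2\eta\,(1+\nu_z^2)\,d\HH^2+\int\chi^2\eta'\,dJ_\rho=-2\int\chi\chi'\eta\,dJ_z .
\end{equation}
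Since $J_z=u_z(\tilde u-2\rho u_\rho)\,dx-\nu_z\,(x'\cdot\nu)\HH^2|_K$, the right-hand side is at most
$$\frac12\int\chi^2\eta\,d\mu+C\int(\tilde u-2\rho u_\rho)^2dx+C\int_K(x'\cdot\nu)^2d\HH^2,$$
where the last two integrals are over $\{\rho,|z|\le2R\}$. By (A) the energy of the core is at most $Ch$, so the core contributes at most $Ch^3\le CM^2$ to them. Since $U=2\rho U_\rho$, the rest contributes at most $C\iint\rho^2|W|^2d\rho\,dz\le CM^2$.

We now estimate the left-hand side. For $R\le\rho\le4R$, let $b:=\rho^{1/2}a$ and $\ell(\rho,z):=\int_{-\pi}^\pi Ub\,d\theta$. By (\ref{dev}), $u_\theta=U_\theta+b_\theta$ and $u_\rho=U_\rho+b_\rho-f_\rho U_\theta+O(M^2)$. We also have $\int UU_\theta\,d\theta=0$ and $\int U_\theta b_\theta\,d\theta=\ell/4$. Therefore the density $j$ of $J_\rho$ with respect to $d\rho\,dz$, and the planar energy $e(\rho,z)$ of the section of $(\tilde u,K)$ in the disc of radius $\rho$, satisfy
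$$j=\int_{-\pi}^\pi(u_\theta^2-\rho^2u_\rho^2+\rho uu_\rho)\,d\theta+\rho+O(M^2)=2\rho+\ell+O(M^2),\qquad \partial_\rho e=2+\partial_\rho\ell+O(M^2).$$
These expansions hold for any deviation of size $O(M)$. Fix $\rho\in[R,2R]$ and cut $W$ off between the radii $\rho$ and $2\rho$. For almost every $z$ this gives a competitor for the cracktip in the disc of radius $2\rho$, with energy $e+2\rho-\ell+O(M^2)$. By (D) this is at least $4\rho$, so $e\ge j-CM^2$. By slicing, the left-hand side of (\ref{poho}) is at least
$$\int\chi^2\eta\,d\mu+\iint\chi^2|\eta'|\,(e-j)\,d\rho\,dz\ge\int\chi^2\eta\,d\mu-CM^2 .$$
This concludes Step 2.

\step{3}{After moving the crack-front by $O(M_k)$, we have $W_k/M_k\to0$ smoothly on compact subsets of $\{\rho>0\}$, along a subsequence.}
By Step 1, a subsequence of $W_k/M_k$ converges and gives a solution $V$ of (\ref{bc}), (\ref{jac}) with the growth required in Lemma \ref{linear}. Let $G\in\G$ and $\chi\in C_c^\infty(\R)$, and let $\eta_s(\rho)$ decrease from $1$ to $0$ on $[s,2s]$. As $J_G$ is divergence free, Step 2, (A), and the Cauchy-Schwarz inequality give
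$$\Big|\int\chi\eta_s'\,d(J_G)_\rho\Big|=\Big|\int\chi'\eta_s\,d(J_G)_z\Big|\le CM_ks^{1/2}.$$
The radial flux differs from the planar flux of the sections by terms quadratic in $W_k$. Dividing by $M_k$ and letting $k\to\infty$, we get $|\int\eta_s'\,N_G(\int\chi V dz,\rho)\,d\rho|\le Cs^{1/2}$. By the mean value theorem, $\int\chi V dz$ is balanced. Hence $V\in\mathcal T$, and we move the crack-front by $M_kV$. Steps 1 and 2 remain valid, with other constants.

\step{4}{For $k$ large, $W_k$ is defined and $|W_k|\le(h_k/2\rho)^{5/4}$ for $h_k/2\le\rho\le1$, $|z|\le1$.}
Take any $z_k\in[-1,1]$ and rescale by $h_k$ around $(0,0,z_k)$. On bounded sets the rescaled measures $\mu_k$ have mass at most $CM_k^2/h_k^2\to0$. A subsequence of the pairs converges to a global minimizer with $u_z=0$. Passing to the limit in $\dive(Se_z)=0$, we see that the limit of the energy measures is invariant in $z$. The same is true of its singular part, whose support is the limit set $K$ by (A). So the limit is a cylinder over a planar global minimizer.

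By (\ref{bound}), the limit has $|W|\le C\rho^{-5/4}$ for large $\rho$. By (D) its section is a cracktip. It is exactly (\ref{U}), since the deviation of any other cracktip is at least of order $1/\rho$. Smooth convergence now shows that, for each fixed $N$, $W_k$ is defined and tends uniformly to $0$ for $h_k/2\le\rho\le Nh_k$, $|z|\le1$.

Suppose that the inequality of Step 4 fails at points $(\rho_k,z_k)$. Then $\rho_k/h_k\to\infty$ by what we have just proved, and $\rho_k\to0$ by Step 3. Rescale by $\rho_k$ around $(0,0,z_k)$ and divide the deviation by $\delta_k:=M_k\rho_k^{-5/4}\to0$. In the limit we obtain a nonzero solution $V=O(\rho^{-3/4})$ of (\ref{bc}), (\ref{jac}). The rescaled measures $\mu_k$ have mass at most $CM_k^2\rho_k^{-2}=o(\delta_k^2)$ on bounded sets, so $V_z=0$. This contradicts Lemma \ref{planar} i).

\medskip
Step 4 gives $h(p_k,1)\le h_k/2$, contrary to (\ref{contra}). \qed

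\pf{Proof of Proposition \ref{front}} For $p\in K$ set
$$\omega(p,r):=\inf\Big\{\sup_{B_1}|\dist(\cdot,K_{p,r})-\dist(\cdot,K')|+\|\nabla u_{p,r}-\nabla u'\|_{L^2(B_1)}\Big\},$$
where $(u',K')$ ranges over the crack-fronts whose edge contains $0$. This quantity is continuous in $r$ and under convergence of the pairs. By (B), smooth convergence away from the edge, and Lemma \ref{liouville}, there is $\varepsilon>0$ with the following property: a global minimizer which is singular at $0$, and has $\omega(0,R)\le\varepsilon$ for every $R\ge1$, is a crack-front.

Suppose that $p_k\in Z_k$ and $p_k\to p$ along a subsequence. Then $p$ lies on the edge of the limit, so $\omega_k(p_k,r)\to0$ locally uniformly in $r>0$. For fixed $k$ we cannot have $\omega_k(p_k,r)\le\varepsilon$ for all $r\le1$. Otherwise the blow-ups at $p_k$ would be crack-fronts, while their discontinuity sets are linear images of cones of type $\mathbb Y$ or $\mathbb T$. Thus there is a largest $r_k<1$ with $\omega_k(p_k,r_k)=\varepsilon$, and $r_k\to0$.

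Rescaling by $r_k$ around $p_k$, we obtain in the limit a global minimizer, singular at $0$, with $\omega(0,1)=\varepsilon$ and $\omega(0,R)\le\varepsilon$ for $R\ge1$. It is a crack-front whose edge contains $0$. Hence $\omega(0,1)=0$, a contradiction. \qed

\section{Proof of Theorem \ref{main}}

We begin in the plane, where $D_r$ denotes the disc of radius $r$ centred at $0$. Let $K_0$ be the union of three unit segments $[0,q_j]$ meeting at $120^\circ$. Let $w_0$ take three distinct constant values on the sectors of the corresponding propeller. Let $U_j$ be the cracktip vanishing at its tip $q_j$, whose half-line contains $[0,q_j]$, and whose jump there has the same sign as that of $w_0$. We define
$$w:=\eta_0w_0+\eta_1U_1+\eta_2U_2+\eta_3U_3 .$$
Here $\eta_0,\dots,\eta_3\ge0$ are smooth, radial about $0,q_1,q_2,q_3$ respectively, and equal to $1$ near their centres. They are positive exactly on the open discs of radius $3/4$ for $\eta_0$, and of radius $1/2$ for the others.

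The function $w$ is supported in $D_2$. Away from $0$ and the tips, it is smooth up to each side of $K_0$, with zero normal derivative and distinct traces. Its Laplacian $\Delta w$, computed outside $K_0$, is bounded.

\begin{lemma}\label{tripod}
There is $\Lambda>0$ such that, for every $v\in SBV(D_3)\cap L^2(D_3)$,
\begin{equation}\label{quad}
E(v;D_3)-E(w;D_3)+2\int_{D_3}(v-w)\Delta w\,dx+\Lambda\int_{D_3}(v-w)^2dx\ge0 .
\end{equation}
\end{lemma}

\pf{Proof} Suppose that (\ref{quad}) fails for $\Lambda=k$ and $v=v_k$. We omit the index, put $\xi:=v-w$, and write $\|\xi\|$ for its $L^2$ norm. Then $0<\|\xi\|\to0$ and $\limsup E(v;D_3)\le E(w;D_3)$. Both terms of $E$ are lower semicontinuous on every open set \cite{AFP}, so
\begin{equation}\label{conv}
\nabla\xi\to0\ \text{ in }L^2,\qquad\HH^1|_{S_v}\rightharpoonup\HH^1|_{K_0}.
\end{equation}

Let $Q(r)$ be the union of four polygons of inradius $r$: an equilateral triangle centred at $0$ and three squares centred at the $q_j$, whose sides meet $K_0$ orthogonally. By (D), we can fix $\delta>0$ so small that $w$ is harmonic off $K_0$, and minimizes $E$ for its own boundary values, in each polygon of $Q(3\delta)$. For $s\in K_0\setminus Q(\delta)$, let $I_s$ be the segment of length $2\delta$ centred at $s$ and normal to $K_0$, with coordinate $y\in(-\delta,\delta)$. These segments are disjoint.

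Let $\tau>0$ be a small constant with $\tau^2\le\delta/2\le1/2$, such that the jump of $w$ on $K_0\setminus Q(\delta)$ is at least $10\tau$. We set
$$n(s):=\#(S_v\cap I_s),\qquad e(s):=\tau^{-2}\big(\|\xi\|_{L^2(I_s)}\|\nabla\xi\|_{L^2(I_s)}+\|\xi\|^2_{L^2(I_s)}\big).$$
We call $s$ \emph{good} if the slicing properties of $SBV$ hold on $I_s$, $n(s)\le1$, and $e(s)\le\tau^2$. Otherwise we call it \emph{bad}.

\step{1}{If $s$ is good, then $v$ has exactly one jump point $y(s)$ on $I_s$, and $|y(s)|\le e(s)$. Moreover $|\xi|\ge2\tau$ on the interval $J_s$ between $0$ and $y(s)$, and $\xi^2\le e(s)$ on $I_s\setminus J_s$.}
On an interval where $\xi$ has no jumps, the oscillation of $\xi^2$ is at most $e(s)$. If the interval has length at least $\delta/2$, then also $\xi^2\le e(s)$ there. If $n(s)=0$, this gives $|\xi(0^\pm)|\le\tau$, which is incompatible with the jump of $w$. So $n(s)=1$. The case $y(s)=0$ is clear, and by symmetry we assume $y(s)>0$. Then $|\xi(0^-)|\le\tau$, hence $|\xi(0^+)|\ge9\tau$, and $\xi^2\ge80\tau^2$ on $J_s$. Therefore $y(s)\le e(s)\le\delta/2$, and the bound on $(y(s),\delta)$ follows.

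\medskip
Let $\zeta:=T(\xi)$, where $T$ is continuous and piecewise linear, $T(t)=t$ for $|t|\le\tau$, $T(t)=0$ for $|t|\ge2\tau$, and $|T'|\le1$. For $r\in(\delta,2\delta)$ put $O(r):=D_3\setminus Q(r)$, let $\mathbf n$ be the outer normal to $Q(r)$, and define
$$\Phi(r):=\int_{O(r)}|\nabla\xi|^2dx,\qquad b(r):=2\int_{\partial Q(r)}\zeta\,\partial_{\mathbf n}w\,d\HH^1 .$$

\step{2}{If $\tau$ is small enough, then for almost every $r$
$$E(v;O(r))-E(w;O(r))+2\int_{O(r)}\xi\Delta w\,dx\ge\tfrac14\Phi(r)-C_\tau\|\xi\|^2-b(r).$$}
We have $|\nabla v|^2-|\nabla w|^2=|\nabla\xi|^2+2\nabla w\cdot\nabla\xi$. The function $\xi-\zeta$ vanishes where $|\xi|\le\tau$, so replacing $\xi$ by $\zeta$ in the two linear terms costs at most $\frac12\Phi(r)+C_\tau\|\xi\|^2$. By the Gauss-Green formula and the Neumann condition,
$$2\int_{O(r)}(\nabla w\cdot\nabla\zeta+\zeta\Delta w)\,dx\ge-b(r)-\mathcal J,\qquad\mathcal J:=2\int_{(S_v\cap O(r))\setminus K_0}|\zeta^+-\zeta^-|\,|\nabla w\cdot\nu|\,d\HH^1 .$$
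Let $S'$ be the part of $S_v\cap O(r)$ lying on the segments $I_s$, and let $S''$ be the rest. On $S'$ put $\sigma:=1-|\nu_y|$. By the area formula,
\begin{equation}\label{length}
\HH^1(S_v\cap O(r))-\HH^1(K_0\cap O(r))=\HH^1(S'')+\int_{S'}\sigma\,d\HH^1+\int(n-1)\,ds,
\end{equation}
where the integrals in $s$ are over $K_0\cap O(r)$.

We estimate $\mathcal J$ with constants $C$ independent of $\tau$. The set $S''$ contributes at most $C\tau\HH^1(S'')$. The bad segments contribute at most $C\tau(\int_{S'}\sigma+\int_{\rm bad}n\,ds)$, and $n\le2(n-1)_++e/\tau^2$ for almost every bad $s$. On a good segment, Step 1 gives $|\zeta^+-\zeta^-|\le2\sqrt e$. Since $|\partial_yw|\le C|y|$, it also gives $|\nabla w\cdot\nu|\le C(\sqrt\sigma+e)$. Hence the integrand of $\mathcal J$ is there at most
$$\tfrac14\sigma+Ce\le(\tfrac14+C\tau^2)\sigma+Ce|\nu_y|.$$
Finally, $(n-1)_-\le e/\tau^2$ by Step 1. So, for $\tau$ small, (\ref{length}) is at least $\mathcal J-C_\tau\int e\,ds$. We conclude by Young's inequality, which gives $C_\tau\int e\,ds\le\frac14\Phi(r)+C_\tau\|\xi\|^2$. From now on $\tau$ is fixed.

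\step{3}{For $k$ large there is a set of radii $r\in(\delta,2\delta)$, of measure at least $\delta/2$, for which
$$E(v;Q(r))-E(w;Q(r))\ge b(r)-C\gamma(r),\qquad\gamma(r):=\|\xi\|\,|\Phi'(r)|^{1/2}+\|\xi\|^2 .$$}
Note that $|\Phi'(r)|=\int_{\partial Q(r)}|\nabla\xi|^2$, and put $\phi(r):=\int_{\partial Q(r)}\xi^2$. Outside a set of radii of measure $o(1)$, we have $|\Phi'(r)|\le1$ and $\phi(r)\le\|\xi\|$. For these radii, $e(s)\le\tau^2$ on the six segments $I_s\subset\partial Q(r)$, so each of them meets $S_v$. By the coarea formula and (\ref{conv}),
$$\int_\delta^{2\delta}\#(S_v\cap\partial Q(r))\,dr\le6\delta+o(1).$$
Hence, on a set of radii of measure at least $\delta/2$, the six segments are good, $v$ has no other jumps on $\partial Q(r)$, $|\Phi'(r)|\le1$, and $\phi(r)\le C\|\xi\|^2$.

Fix such a radius. Define $\tilde\xi$ on $\partial Q(r)$ by replacing $\xi$, on each $J_s$, by its limit at $y(s)$ from outside $J_s$. Then $\tilde\xi\in W^{1,2}(\partial Q(r)\setminus K_0)$, $\int\tilde\xi^2\le\phi(r)$, and $\tilde\xi^2\le C\gamma(r)\le\tau^2$. In particular $\tilde\xi=\zeta$ outside the intervals $J_s$, whose total length is at most $C\gamma(r)$.

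For $0<\lambda\le\delta$, extend $\tilde\xi$ to $Q(r+\lambda)\setminus Q(r)$ along the rays from the centres, with a linear cut-off. The extension $\hat\xi$ jumps only on $K_0$, and
$$\int|\nabla\hat\xi|^2dx\le C\big(\lambda|\Phi'(r)|+\lambda^{-1}\|\xi\|^2\big)\le C\gamma(r)$$
for a suitable $\lambda$. We compare $w$ with the function equal to $v$ in $Q(r)$ and to $w+\hat\xi$ outside. On $\partial Q(r)$ it jumps only along the $J_s$. Since $\int\nabla w\cdot\nabla\hat\xi=-\int_{\partial Q(r)}\tilde\xi\,\partial_{\mathbf n}w$, the minimality of $w$ gives Step 3.

\medskip
Put $\Psi:=\Phi+k\|\xi\|^2$. Adding Steps 2 and 3, and using the failure of (\ref{quad}), we get $\Psi\le C\|\xi\|\,|\Psi'|^{1/2}$ for $k$ large, on a set of measure at least $\delta/2$. On this set the nondecreasing function $1/\Psi$ has derivative at least $c\|\xi\|^{-2}$. Since $0<1/\Psi\le k^{-1}\|\xi\|^{-2}$, this is impossible for $k$ large. \qed

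\pf{Proof of Theorem \ref{main}} Let $\beta_0:=\Lambda+1$ and $g_0:=w-\Delta w/\beta_0$. Let $F_0$ be the planar functional (\ref{F}) on $D_3$ with these data, and put $m_0:=F_0(w)$. Lemma \ref{tripod} says that
\begin{equation}\label{unique}
F_0(v)\ge m_0+\int_{D_3}(v-w)^2dx .
\end{equation}
For $l$ large, let $g_l(x,y,z):=g_0(x,y)1_{(0,l)}(z)$. We consider (\ref{F}) with
\begin{equation}\label{data}
\beta=\beta_0,\qquad\Omega\supset(-2l,2l)^3,\qquad\|g\|_\infty<\|g_0\|_\infty+1,\qquad\|g-g_l\|_{L^2(\Omega)}<1/l .
\end{equation}
Let $(u,K)$ be any minimizer. We shall prove that it has an exotic point if $l$ is large, independently of $\Omega$, $g$, and $u$. For this it is enough to argue along an arbitrary sequence of such minimizers with $l\to\infty$.

The theorem then follows. Indeed, the data $g$ in (\ref{data}) form an open subset of $L^\infty(\Omega)$ which meets $C_c^\infty(\Omega)$. Moreover, a translation and the dilation by $(\beta/\beta_0)^{1/2}$ reduce any $\Omega$ and any sufficiently large $\beta$ to this situation.

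\step{1}{There is a cube $P=(-t,t)^3$ such that $Z\cap\partial P$ lies within distance $o(1)$ of $q:=(0,0,t)$.}
Let $F_l(u;A)$ be the functional with datum $g_l$, restricted to $A$. Comparing $u$ with $w1_{(0,l)}$ and using (\ref{data}), we find $F_l(u;\Omega)\le lm_0+C$. On the other hand, slicing and (\ref{unique}) give
$$F_l(u;D_3\times I)\ge m_0|I|+\int_{D_3\times I}(u-w)^2dx$$
for every interval $I\subset(0,l)$. Consider the shells $N_t:=(-t-1,t+1)^3\setminus[-t+1,t-1]^3$ with $l/4\le t\le l/2$. At least $cl$ of them are disjoint, so one satisfies $F_l(u;N_t)\le2m_0+C/l$. With $N':=D_3\times(t-1,t+1)\subset N_t$, it follows that
$$F_l(u;N_t\setminus N')\to0,\qquad\int_{N'}(u-w)^2dx\to0,\qquad F_l(u;N')\to2m_0 .$$

Translate so that $q=0$. By lower semicontinuity, $\nabla u\to\nabla w$ in $L^2(N')$, and the area measure of $K$ in $N'$ converges to that of $K_0\times\R$, with convergence of the masses. By (A), $K$ converges to $K_0\times\R$ locally in $N'$ in the Hausdorff sense, and $K\cap\partial P$ lies within $o(1)$ of $K_0\times\{0\}$.

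By (C), points of $Z$ cannot converge to a regular point of $K_0\times\R$. Nor can they converge to a point $(q_j,0)$. Indeed, rescaling around it by radii which tend to $0$ slowly enough, we would get an admissible sequence contradicting Proposition \ref{front}. This proves Step 1.

\step{2}{For $l$ large, $\overline Z\setminus Z$ meets $\overline P$.}
Suppose not. Note that $\overline Z\setminus Z$ is closed, since $Z$ is locally closed. By (C) there is a fixed $r>0$ such that, for $l$ large, $K$ is the $C^1$ image of a cone of type $\mathbb Y$ in $B_{2r}(q)$. Let $D$ be the disc of radius $r$ centred at $q$ in the top face of $P$. By the $C^1$ convergence at regular points, $\partial D$ meets $K$ transversally in exactly three points.

We perturb $\partial P$ slightly in the interior of $D$, so that it is transversal to the three faces and to their common curve. Then $K\cap D$ is a finite graph, possibly with some closed curves. It has three vertices of degree one, and its other vertices are the points of $Z\cap D$, which have degree three. The sum of the degrees is even, so $Z\cap D$ has an odd number of points. By Step 1, $Z\cap\partial P=Z\cap D$.

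On the other hand, $Z\cap\overline P$ is compact by our assumption, so it too is a finite graph. Its vertices in $P$ have degree four, and the points of $Z\cap\partial P$ have degree one. Hence $Z\cap\partial P$ has an even number of points, a contradiction.

\step{3}{Every point $p\in(\overline Z\setminus Z)\cap\Omega$ is exotic.}
The point $p$ is singular, so every blow-up at $p$ is singular at $0$. If one of them were of type $\mathbb Y$ or $\mathbb T$, then (C) would give $p\in Z$. If one of them were a crack-front, then Proposition \ref{front} would give $p\notin\overline Z$. \qed

\pf{Proof of Corollary \ref{cor}} Take any blow-up at the point $p$ found above. Since $p$ is singular and $p\notin Z$, (C) gives $\int_{B_r(p)}|\nabla u|^2>\varepsilon_0r^2$ for all small $r$, and the lower bound passes to the limit. If the blow-up were invariant along a line, its cross-section would be a planar global minimizer. By \cite{Dea} it would be a line, a propeller, or a cracktip, and the blow-up would be standard. \qed

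\section{Polyhedral cones}

Let $(u,K)$ be as in Theorem \ref{poly}, and put $\Gamma:=K\cap\mathbb S^2$. We use two results of \cite{L1}. First, if $K$ is the cone over finitely many $C^2$ arcs, then $u$ is homogeneous of degree $1/2$ after subtracting a locally constant function. Second, if $K$ is a single plane sector, then $(u,K)$ is standard.

We assume from now on that $u$ is homogeneous. Its restriction to $\mathbb S^2\setminus\Gamma$ solves a Neumann eigenvalue problem, so it is bounded. Since $x\cdot\nabla u=u/2$, a blow-up at a point of $\Gamma$ is invariant in the radial direction. By (D), $\Gamma$ is a graph with geodesic edges, whose vertices are tips or triple junctions with angles of $120^\circ$. We count a whole great circle as an edge.

Near a tip $\nabla u$ is unbounded. In each sector at a junction, separation of variables shows that the spherical gradient of $u$ is $O(s^{1/2})$ and that $D^2u=O(s^{-1/2})$, where $s$ is the distance from the junction. As the faces are flat, the Euler conditions give
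\begin{equation}\label{flat}
\partial_\nu u^\pm=0,\qquad|\nabla u^+|=|\nabla u^-|\qquad\text{on every face.}
\end{equation}

Let $X$ be a vector field, smooth outside $0$ and homogeneous of degree $0$, such that $X\cdot\nu$ is constant on each face. Let $w$ be homogeneous of degree $-1/2$ and belong to $W^{1,2}(\mathbb S^2\setminus\Gamma)$. We set
$$p:=\nabla u,\qquad\gamma:=\nabla w-DX^Tp,\qquad\Theta:=\gamma+(\dive X)p-DX\,p,$$
$$\mathcal Q(X,w):=\int_{\mathbb S^2}\Big(|\gamma|^2+2\gamma\cdot\big((\dive X)p-DX\,p\big)+\tfrac12\big((\dive X)^2-{\rm tr}\,(DX^2)\big)|p|^2\Big)\,d\HH^2 .$$

\begin{lemma}\label{second}
We have $\mathcal Q(X,w)\ge0$. If $\mathcal Q(X,w)=0$ and $w$ is smooth up to the sides of the faces, then $\Theta\cdot\nu=0$ on both sides of every face.
\end{lemma}

\pf{Proof} Transport the pair $(u+tw,K)$ by the map $x\mapsto x+tX$. After a change of variables, the coefficient of $t^2$ in the Dirichlet integrand is the integrand of $\mathcal Q$. The coefficient of $t^2$ in the area element is $\frac12|\nabla_K(X\cdot\nu)|^2$ plus the determinant of the tangential part of $DX$. Both terms vanish, the second because $DX\,x=0$.

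Now multiply $X$ and $w$ by $\chi(T^{-1}\log|x|)$, with $\chi\in C_c^\infty(\R)$. The variation has compact support, and the coefficient of $t^2$ in the energy is $T\mathcal Q(X,w)\int\chi^2+O(1)$. Letting $T\to\infty$, we obtain $\mathcal Q\ge0$. In the case of equality, $w$ minimizes $\mathcal Q(X,\cdot)$, and $\Theta\cdot\nu=0$ is the natural boundary condition. \qed

We shall use that, for a field homogeneous of degree $-2$, the divergence at a point of $\mathbb S^2$ equals the spherical divergence of the tangential part.

\medskip
\pf{Proof of Theorem \ref{poly}} We proceed in three steps.

\step{1}{If $\Gamma$ contains a simple closed curve, then $\nabla u=0$.}
Orient $\nu$ coherently along such a curve. We choose $X$ vanishing near the tips, with $X\cdot\nu=1$ on the curve and $X\cdot\nu=0$ on all the other edges. Near a junction of the curve, a constant vector tangent to the third edge has these properties; a partition of unity gives $X$. Take $w:=X\cdot p$, so that $\gamma=D^2u\,X$ and $\Theta=\curl(p\times X)$. Since $u$ is harmonic, a direct computation shows that the integrand of $\mathcal Q$ is $\dive\Xi$, where
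$$\Xi:=(X\cdot p)\Theta-(p\cdot DX\,p)X+\tfrac12|p|^2\big((\dive X)X-DX\,X\big)+(p\cdot DX\,X)p .$$
On each side of a face, the Neumann condition gives $\Theta\cdot\nu=(X\cdot\nu)\,\partial_\nu^2u$ and
$$\Xi\cdot\nu=(X\cdot\nu)\Big(-\dive_K\big((X\cdot p)p\big)+\tfrac12X\cdot\nabla_K|p|^2\Big)+\tfrac12|p|^2\big((\dive X)X-DX\,X\big)\cdot\nu .$$
We apply the divergence theorem on $\mathbb S^2\setminus\Gamma$. The vertices give no contribution, because $\Xi=O(s^{-1/2})$ at the junctions and $\Xi=0$ near the tips. The terms containing $|p|^2$ cancel between the two sides, by (\ref{flat}). The field $(X\cdot p)p$ is homogeneous of degree $-1$, so the integral of its divergence along an edge reduces to endpoint terms. These vanish, because $p$ is radial at the junctions. Hence $\mathcal Q(X,w)=0$, and Lemma \ref{second} gives $\partial_\nu^2u=0$ on both sides of the curve.

Fix an edge of the curve, with normal $\nu$, and a component of $\R^3\setminus K$ adjacent to it. The harmonic function $\partial_\nu u$ has zero Cauchy data, so it vanishes in that component. If the edge is a great circle, the trace of $u$ is harmonic and homogeneous of degree $1/2$ on a punctured plane. It is therefore zero, and so is $u$. Otherwise the edge ends at a junction, where the component is bounded by a second face, with normal $\nu'$ and $|\nu\cdot\nu'|=1/2$. The function $\partial_{\nu'}u$ vanishes on that face and is locally constant in the direction $\nu$, so it vanishes identically. Thus $u$ is locally a harmonic function of one variable, and by homogeneity $u=0$ in the component.

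Since $\mathbb S^2\setminus\Gamma$ is disconnected, each of its components is adjacent to an edge lying on a simple closed curve. This proves Step 1.

\medskip
By (B), we may now assume that $\Gamma$ contains no closed curve. Then $\R^3\setminus K$ is connected.

\step{2}{$\Gamma$ has no junctions.}
Let $a_1,a_2,a_3$ be the three limits of $u$ at a junction. The limits of $|\nabla u|$ are $|a_i|/2$, so (\ref{flat}) gives $|a_1|=|a_2|=|a_3|$. Hence two of the $a_i$ coincide. On the face between these two sectors, take a point of $\Gamma$ at a small distance $s$ from the junction. Since $\nabla u$ is bounded there, the oscillation of $u$ in the ball of radius $s/2$ around this point is at most $Cs$. With a cut-off function we make $u$ constant in the ball of radius $s/4$, and we remove the part of $K$ inside it. This costs at most $Cs^3$ and saves $\pi s^2/16$. The separation condition is empty, so this contradicts minimality.

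\step{3}{$\Gamma$ is a single arc.}
By Step 2, $\Gamma$ consists of disjoint arcs $\Gamma_1,\dots,\Gamma_N$. We denote their cones by $K_i$ and their normals by $\nu_i$. Suppose that $N\ge2$. We translate one piece while keeping the others fixed, adapting the idea used in the plane in \cite{Dea}.

Let $\zeta$ be smooth outside $0$ and homogeneous of degree $0$, equal to $1$ near $\Gamma_1$ and to $0$ near the other arcs. Put $a:=\nabla\zeta\cdot p$ and $b:=\nabla\zeta\times p$. These are smooth outside $0$ and homogeneous of degree $-3/2$, and $\dive b=0$. Since $\Delta_{\mathbb S^2}-\frac14$ is invertible, there is a vector field $w$, smooth outside $0$ and homogeneous of degree $-1/2$, with $\Delta w=\nabla a-\curl b$. Then $\dive w-a$ and $\curl w-b$ are harmonic in $\R^3\setminus\{0\}$ and homogeneous of noninteger degree, so they vanish. Expanding, we find
$$\sum_{i=1}^3\mathcal Q(\zeta e_i,w_i)=\int_{\mathbb S^2}\big(|Dw|^2-2a\dive w-2b\cdot\curl w+a^2+|b|^2\big)=\int_{\mathbb S^2}\dive\big(Dw\,w-(\dive w)w\big)=0 .$$
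By Lemma \ref{second} each term vanishes, and $\partial_\nu w=0$ on the faces.

The field $H:=w+(1-\zeta)p$ is smooth, divergence free, and curl free on the connected set $\R^3\setminus(K_2\cup\dots\cup K_N)$. So $H=\nabla u'$, where $u':=2x\cdot H$ is harmonic and homogeneous of degree $1/2$. Moreover $u-u'$ is smooth near $\Gamma_2,\dots,\Gamma_N$. On $K_1$ we have $\nabla\partial_{\nu_1}u'=\partial_{\nu_1}w=0$. By homogeneity and unique continuation, $\partial_{\nu_1}u'\equiv0$. Thus $u'$ is locally a planar harmonic function of degree $1/2$, and $|H|^2\dist(\cdot,\R\nu_1)$ is constant.

Now $H$ is unbounded near the tips of $\Gamma_2,\dots,\Gamma_N$, so all these tips belong to $\{\nu_1,-\nu_1\}$. Hence $N=2$, and $K_2$ is a half-plane with edge $\R\nu_1$. Exchanging the roles of the two arcs, we can choose coordinates in which
$$K_1=\{y=0,\ x\le0\},\qquad K_2=\{z=0,\ x\ge0\}.$$
The function $u'$ is the blow-up of $u$ at $e_y$. Writing $U$ in Cartesian coordinates, we get $u'=\pm U(-x,z)$. In the same way, $u-u''$ is smooth near $\Gamma_1$, where $u''=\pm U(x,y)$. Then $u-u'-u''$ is harmonic in $\R^3\setminus\{0\}$ and homogeneous of degree $1/2$, so it is zero. On $K_1$ we obtain
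$$|\nabla u^+|^2-|\nabla u^-|^2=4\,\partial_xu'\,(\partial_xu'')^+,$$
which does not vanish for $z\ne0$. This contradicts (\ref{flat}).

\medskip
Thus $K$ is a plane sector, and $(u,K)$ is standard by \cite{L1}. \qed

\end{document}
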